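# Asymptotic completeness and local decay for time-dependent potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_t\psi=(-\Delta+V(t,x))\psi$ on $\mathbb R^n$, $n\ge3$, for real potentials with $|V|\le A\langle x\rangle^{-\sigma}$, $\sigma>5$. With no smallness and no assumption on the dependence on $t$, we prove that the data which scatter form a subspace of finite codimension, bounded in terms of $n,\sigma,A$. We deduce asymptotic completeness for almost every realization of any time-stationary potential, in particular for almost every phase of a quasi-periodic potential in $\mathbb R^3$. An example shows that exceptional phases occur. For almost periodic potentials with $n\ge5$ there are no exceptional phases. Local decay and endpoint Strichartz estimates then hold with no spectral hypothesis for $n\ge6$, but not for $n=5$.

## 1. Introduction

Let $H_0=-\Delta$ on $\mathcal H=L^2(\mathbb R^n)$, $n\ge3$. Throughout, $V$ is real and measurable, and
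$$|V(t,x)|\le A\langle x\rangle^{-\sigma},\qquad \sigma>5.\tag{1.1}$$
Let $U(t,t')$ be the unitary propagator of $H_0+V(t)$, and write $\psi(t)=U(t,0)f$. By Cook's method the isometries
$$\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}U(0,t)e^{-itH_0}$$
exist. Their ranges consist of the data that scatter. The spaces of *non-scattering states* are
$$\mathcal B_\pm=(\operatorname{Ran}\Omega_\pm)^\perp=\{f:\ e^{itH_0}\psi(t)\rightharpoonup0\text{ as }t\to\pm\infty\}.$$

In the geometric spirit of [EV], call $f$ a *bound state*, written $f\in\mathcal H_{\rm b}$, if
$$\lim_{R\to\infty}\limsup_{T\to\infty}\frac1{2T}\int_{-T}^T\Big(\|1_{|x|>R}\psi(t)\|^2+\|1_{H_0>R}\psi(t)\|^2\Big)dt=0 .$$
Scattering solutions leave every ball and inner products are conserved, so $\mathcal H_{\rm b}\subset\mathcal B_+\cap\mathcal B_-$. *Asymptotic completeness* is the statement
$$\mathcal H=\mathcal H_{\rm b}\oplus\operatorname{Ran}\Omega_+=\mathcal H_{\rm b}\oplus\operatorname{Ran}\Omega_- .\tag{AC}$$

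### Previous results

Completeness is known for time-periodic potentials (Yajima [Yj], Howland [H]), for small potentials (see Rodnianski–Schlag [RoS]), and for Markovian potentials (Pillet [P]). Goldberg [G] proved Strichartz estimates in the periodic case under a spectral hypothesis. Yafaev [Yf] showed that unitarity can fail in time-dependent scattering.

For general large potentials, Kitada–Yajima [KY] characterized the scattering states. Soffer–Wu [SW1], following Liu–Soffer [LS], proved that every solution is asymptotically a free wave plus a "weakly localized" part living in $|x|\le t^{1/2+\epsilon}$. These results do not limit how many weakly localized states there are.

For quasi-periodic potentials the thresholds of the Floquet operator are dense, which obstructs Mourre theory. The best result I know is that of Soffer–Wu [SW2], for finite sums of periodic potentials with $\sigma>6$. They obtain local decay for $n\ge8$. For $n\ge5$ they obtain $\dim\mathcal B_\pm<\infty$, and, under an extra localization hypothesis on bound states, local decay and Strichartz estimates. Their proof takes $\mathcal B_+=\mathcal B_-$ as an input from Floquet theory. Their compactness argument, like Tao's [T], needs $n\ge5$.

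### New results

**Theorem 1.** *Let $n\ge3$. There is $N=N(n,\sigma,A)<\infty$ such that $\dim\mathcal B_\pm\le N$ for every $V$ satisfying (1.1).*

Thus there are $d\le N$ fixed solutions $\psi_1,\dots,\psi_d$ such that every solution has the form
$$\psi(t)=e^{-itH_0}f_++\sum_{j=1}^dc_j\psi_j(t)+o_{L^2}(1),\qquad t\to+\infty .$$
Also, the scattering operator $\Omega_+^*\Omega_-$ is unitary modulo finite rank.

Next let $\theta\mapsto\theta_t$ be a flow on a space $\Theta$. Put $V_\theta(t,x)=v(\theta_t,x)$, where $v$ is real and measurable and $|v|\le A\langle x\rangle^{-\sigma}$. Quasi-periodic potentials correspond to $\Theta=\mathbb T^d$ and $\theta_t=\theta+\omega t$.

**Theorem 2.** *Let $n\ge3$. If the flow is measurable and preserves a probability measure, then (AC) holds for almost every $\theta$. In particular the scattering operator is almost surely unitary.*

No Diophantine, mixing or non-resonance condition is required. The words "almost every" cannot be removed.

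**Theorem 3.** *Let $n=3$ and let $\omega\in\mathbb R^2$ be rationally independent. There is a continuous real $v$ on $\mathbb T^2\times\mathbb R^3$, vanishing for $|x|\ge2$, such that $V(t,x)=v(\omega t,x)$ is smooth with bounded derivatives and (AC) fails. More precisely, some unit vector $f\in\mathcal B_+\cap\mathcal B_-$ satisfies*
$$\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\|1_{|x|\le R}\psi(t)\|^2dt=0\quad\text{for all }R.\tag{1.2}$$
*If $\omega$ is Liouville, $v$ can be taken in $C^\infty(\mathbb T^2\times\mathbb R^3)$.*

The last theorem removes the extra hypothesis of [SW2] in the optimal range of dimensions. A flow is *minimal* if all its orbits are dense. This covers all potentials that are almost periodic in $t$ with values in $L^\infty$.

**Theorem 4.** *Let $\Theta$ be a compact metric space with a continuous minimal flow, and let $\theta\mapsto v(\theta,\cdot)\in L^\infty$ be continuous.*

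*(a) If $n\ge5$, then (AC) holds for every $\theta$, and bound states have precompact orbits.*

*(b) If $n\ge6$, then uniformly in $\theta$, for $f\perp\mathcal H_{\rm b}$, $\eta>1$, $2\le p\le\infty$ and $2/p+n/r=n/2$,*
$$\|\langle x\rangle^{-\eta}\psi\|_{L^2(\mathbb R;L^2)}+\|\psi\|_{L^p(\mathbb R;L^r)}\le C\|f\|.\tag{1.3}$$

*(c) If $n=5$, then $\|\langle x\rangle^{-\sigma/2}\psi\|_{L^4(\mathbb R;L^2)}\le C\|f\|$ for $f\perp\mathcal H_{\rm b}$. However, (1.3) fails for some time-independent $V\in C_c^\infty$.*

*(d) For any $n\ge3$, and without minimality, (1.3) holds for all $f$ under the following non-resonance condition: for no $\theta$ does $\psi(t)=-i\int_{-\infty}^te^{-i(t-t')H_0}V_\theta\psi(t')\,dt'$ have a nonzero solution with $\langle x\rangle^{-\sigma/2}\psi\in L^\infty_tL^2_x$.*

I do not claim that $\sigma>5$ is optimal, and dimensions $1$ and $2$ are not treated.

### Method

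By Theorem 3, non-scattering orbits in $\mathbb R^3$ need not be precompact, even on average. We therefore count them spectrally. On a long time window they give approximate zero modes of a Birman–Schwinger operator on Howland's space $L^2_tL^2_x$ [H].

Multiplication by $e^{ist}$ commutes with any potential and shifts the energy. We show that this shift is monotone, up to a term removed by spectral averaging (compare [W], [SiW]). The threshold singularity in dimensions 3 and 4 has the favourable sign. This use of the shift was suggested by the eigenvalue spacing argument of Gérard–Kappeler [GK].

## 2. Preliminaries

Inner products are antilinear in the first slot, and $S[\xi]=\langle\xi,S\xi\rangle$. Put
$$w=A^{1/2}\langle x\rangle^{-\sigma/2},\qquad V=w^2a,\qquad |a|\le1,\qquad k(t)=we^{-itH_0}w .$$
Statements about negative times follow from those about positive times by considering $\overline{\psi(-t)}$.

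The free $L^{p'}\to L^p$ bounds and Hölder's inequality give
$$\|\langle x\rangle^{-\rho}e^{-itH_0}\langle x\rangle^{-\rho}\|\lesssim\langle t\rangle^{-\beta}\qquad(0\le\beta\le n/2,\ \beta<\rho).\tag{2.1}$$
Let $\mathsf J$ be the operator with integral kernel $1$. Since $|e^{i|x-y|^2/4t}-1|\lesssim|t|^{-\beta}\langle x\rangle^{2\beta}\langle y\rangle^{2\beta}$, a Hilbert–Schmidt estimate gives
$$\|\langle x\rangle^{-\rho}(e^{-itH_0}-(4\pi it)^{-n/2}\mathsf J)\langle x\rangle^{-\rho}\|\lesssim|t|^{-n/2-\beta}\qquad(0\le\beta\le1,\ \rho>\tfrac n2+2\beta).\tag{2.2}$$
In particular $\|k(t)\|\lesssim\langle t\rangle^{-\min(n,5)/2}$. Approximating $w$ by compactly supported functions shows that $k(t)$ is compact and norm continuous for $t\neq0$.

For a solution with $\|f\|\le1$, define
$$\phi(t)=e^{itH_0}\psi(t),\qquad \kappa(t,t')=\langle\phi'(t),\phi'(t')\rangle=\langle V\psi(t),e^{-i(t-t')H_0}V\psi(t')\rangle .$$
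Then
$$|\kappa(t,t')|\lesssim\langle t-t'\rangle^{-\min(n/2,5)}.\tag{2.3}$$
For $n\le6$ the function $q(t)=\int V\psi\,dx$ is bounded, and for $0\le\beta\le1$,
$$\kappa(t,t')=(4\pi i(t-t'))^{-n/2}\,\overline{q(t)}q(t')+O(|t-t'|^{-n/2-\beta}).\tag{2.4}$$

If $f\in\mathcal B_+$, then $\phi\rightharpoonup0$ at $+\infty$. Hence, for $t_0\le t\le t'$,
$$\langle\phi(t)-\phi(t_0),\phi(t')\rangle=-\int_{t_0}^t\int_{t'}^\infty\kappa(u,u')\,du'du .\tag{2.5}$$
Let $g$ be real with $g'\in C_c^\infty(t_0,\infty)$ and $g(t_0)=0$. Multiplying (2.5) by $2g'(t)g'(t')$ and integrating over $t<t'$ gives
$$\Big\|\int g'\phi\Big\|^2=2\operatorname{Re}\int gg'\,\langle\phi(t_0),\phi\rangle-\operatorname{Re}\iint_{t_0<t<t'}(g(t')-g(t))^2\kappa(t,t')\,dt\,dt'.\tag{2.6}$$

## 3. A reference resolvent

To give the perturbation a sign, put $H_1=H_0+2w^2$ and $b=2-a\in[1,3]$. Then $H_0+V=H_1-wbw$. For $\operatorname{Im}z>0$ let
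$$G_0(z)=w(H_0-z)^{-1}w,\qquad G(z)=w(H_1-z)^{-1}w .$$
All constants in this section depend only on $n,\sigma,A$. Set
$$m(z)=i\sqrt z,\quad\mu(r)=r^{-1/2}\quad(n\ne4);\qquad m(z)=-z\log(-z),\quad\mu(r)=\log(e^2+1/r)\quad(n=4).$$
In both cases $\mu$ decreases and $r^{1/2}\mu(r)$ is nondecreasing.

**Lemma 3.1.** *$G_0$ and $G$ extend to norm continuous, compact-valued functions on $\operatorname{Im}z\ge0$. They are $C^1$ away from $0$, and they and their derivatives vanish at infinity. There is an operator $\Pi\ge0$ of rank at most one such that $G'(z)-m'(z)\Pi$ has a norm limit as $z\to0$.*

*Proof.* We have $G_0(z)=i\int_0^\infty e^{izt}k(t)\,dt$. For $n\ge5$, $\langle t\rangle\|k(t)\|$ is integrable. So $G_0$ is $C^1$ on the closed half-plane, and the Riemann–Lebesgue lemma gives the decay at infinity.

For $n=3,4$, by (2.2), the same argument applies to $k(t)-1_{t>1}(4\pi it)^{-n/2}P_w$, where $P_w=|w\rangle\langle w|$. The subtracted term contributes $P_w$ times the exponential integral $i\int_1^\infty e^{izt}(4\pi it)^{-n/2}dt$. This integral equals $c_nm(z)$ plus an entire function, with $c_3=1/4\pi$ and $c_4=1/16\pi^2$. Rotating the contour to $t=1+iy/z$ shows that it and its derivative are $O(1/|z|)$ at infinity.

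The inverse $D(z)=(1+2G_0(z))^{-1}$ exists on the closed half-plane. For non-real $z$ this follows from self-adjointness, and for $z\le0$ from $G_0(z)\ge0$. For $z>0$ it is the Agmon–Kato theorem: a null vector would give a positive eigenvalue of $H_1$, and there is none [RS, §§XIII.8, XIII.13].

Now $G=DG_0$ and $G'=DG_0'D$. For $n\ge5$ take $\Pi=0$. For $n=3,4$ take $\Pi=c_nD(0)P_wD(0)$. The last assertion follows because $D(z)=D(0)+m(z)D_1+o(|m(z)|)$ for some operator $D_1$, and $mm'$ has a finite limit at $0$. ∎

Since $G_0$ and $G$ are bounded, Kato's smoothing theorem [RS, §XIII.7] gives
$$\int_{\mathbb R}\|we^{-itH_j}\xi\|^2dt\lesssim\|\xi\|^2,\qquad j=0,1.\tag{3.1}$$

For real $E,\lambda$ and $s>0$ define
$$Y(E)=\operatorname{Im}G(E)\ge0,\qquad X_\lambda(E)=\operatorname{Re}G(E)+\lambda Y(E)=\operatorname{Im}\big((\lambda+i)G(E)\big),$$
$$W(E)=s\big(1+\mu(|E|+s)\Pi\big).$$
By Lemma 3.1, $G'(z)$ is a bounded operator plus a scalar $O(\mu(|z|))$ times $\Pi$. For $0<y\le s$ we have $\mu(|E+iy|)\le(2s/y)^{1/2}\mu(|E|+s)$. Integrating in $y$ gives
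$$|\langle\xi',(G(E+iy)-G(E))\xi\rangle|\le C(y/s)^{1/2}\,W(E)[\xi']^{1/2}\,W(E)[\xi]^{1/2},\qquad0\le y\le s.\tag{3.2}$$

**Lemma 3.2 (monotonicity).** *There are $M,\alpha,c>0$ such that for all $E\ne0$ and $\lambda\in[\frac12,3]$,*
$$X_\lambda'(E)+MY(E)\ge\alpha\big(X_\lambda(E)-\tfrac14\big)+c\mu(|E|)\Pi .$$

*Proof.* Let $\alpha=1/(20A)$. We have $X_\lambda[\xi]\le\sqrt{10}\,\|G\xi\|\|\xi\|\le20\|G\xi\|^2+\frac18\|\xi\|^2$. So it suffices to prove
$$X_\lambda'+MY\ge A^{-1}G^*G-\alpha/8+c\mu\Pi .\tag{3.3}$$
Since $w^2\le A$, the resolvent identity gives
$$\operatorname{Im}G(z)\ge A^{-1}(\operatorname{Im}z)\,G(z)^*G(z),\qquad G'(E)\ge A^{-1}G(E)^2\quad(E<0).\tag{3.4}$$

*Small $E$.* Both $G$ and $G'-m'\Pi$ have limits at $0$. Apply the second inequality of (3.4) at a fixed $E_*<0$ close enough to $0$. For all small $E\neq0$ we get
$$X'_\lambda(E)\ge A^{-1}G^*G(E)-\alpha/8+\big(\operatorname{Im}((\lambda+i)m'(E))-m'(E_*)\big)\Pi .$$
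For $n\neq4$, the quantity $\operatorname{Im}((\lambda+i)m'(E))$ equals $\frac12|E|^{-1/2}$ if $E<0$ and $\frac\lambda2E^{-1/2}$ if $E>0$. For $n=4$ it is at least $\log(1/|E|)-1$. So the coefficient of $\Pi$ is at least $\mu(|E|)/8$ on some set $0<|E|\le E_0$. There (3.3) holds for all $M\ge0$ and $c\le1/8$.

*The range $|E|\ge E_0$.* By uniform continuity of $G'$, as $y\downarrow0$,
$$y^{-1}\operatorname{Im}G(E+y(\lambda+i))=y^{-1}Y(E)+X_\lambda'(E)+o(1),$$
uniformly in $E$ and $\lambda$. By (3.4) the left side is at least $A^{-1}G^*G(E)-o(1)$. Fix $y$ so that the errors total at most $\alpha/16$. Take $M=1/y$, and take $c\le1/8$ with $c\mu(E_0)\|\Pi\|\le\alpha/16$. ∎

## 4. From weak convergence to strong averages

**Lemma 4.1.** *Let $f\in\mathcal B_+$ and $h\in L^\infty(1,2)$. For $j=0,1$,*
$$\Big\|\int_1^2h(\tau)e^{iT\tau H_j}\psi(T\tau)\,d\tau\Big\|\to0\qquad(T\to\infty).$$

*Proof.* Assume $\|f\|\le1$. Steps 1–3 treat $j=0$. By density in $L^1$, we may there take $h=g'\in C_c^\infty(1,2)$ real, with $g(0)=0$.

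**Step 1: reduction to a scalar term.** Apply (2.6) to $g(t/T)$ with $t_0=0$. The first term tends to $0$ by weak convergence.

In the second term, the factor $(g(t'/T)-g(t/T))^2$ vanishes unless $t\le2T$, and it is $O(\min(1,|t-t'|^2/T^2))$. Hence any part of $\kappa$ that is $O(|t-t'|^{-5/2})$ contributes $O(T^{-1/2})$. By (2.3), this settles $n\ge5$.

For $n=3,4$, by (2.4) and rescaling, it remains to show that
$$I_T=\int_0^2\!\!\int_0^\infty K(\tau,y)\,\overline{q_T(\tau)}\,q_T(\tau+y)\,dy\,d\tau\to0,$$
where
$$K(\tau,y)=(g(\tau+y)-g(\tau))^2y^{-n/2},\qquad q_T(\tau)=T^{1-n/4}q(T\tau).$$

**Step 2: $Q_T(\tau)=\int_0^\tau q_T$ tends to $0$ locally uniformly.** We first claim that
$$|Q_T(\tau)-Q_T(\tau')|\lesssim|\tau-\tau'|^{n/4}.\tag{4.1}$$
Equivalently, $|\int_t^{t+\ell}q|\lesssim\ell^{n/4}$. This is clear if $n=4$ or $\ell\le1$. Otherwise, test $V\psi=i\partial_t\psi+\Delta\psi$ against $\chi_\ell=\chi(x/\sqrt\ell)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. This gives
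$$\Big|\int_t^{t+\ell}\langle\chi_\ell,V\psi\rangle\Big|\le2\|\chi_\ell\|+\ell\|\Delta\chi_\ell\|\lesssim\ell^{3/4}.$$
Since $\|(1-\chi_\ell)V\psi\|_{L^1}\lesssim\ell^{-1}$, the claim follows.

By Arzelà–Ascoli, it suffices to show that any locally uniform limit $Q$ of a sequence $Q_T$, $T\to\infty$, vanishes. Given $\zeta\in C_c^\infty(0,\infty)$, choose a radial $F$ with $\hat F\in C_c^\infty(\mathbb R^n\setminus0)$ and
$$(e^{-i\tau H_0}F)(0)=z(\tau):=\int e^{-i\tau E}\zeta(E)\,dE .$$
The functions $F_T=T^{-n/4}F(x/\sqrt T)$ tend weakly to $0$. Since $f\in\mathcal B_+$,
$$\langle F_T,f\rangle=i\int_0^\infty\langle e^{-itH_0}F_T,V\psi\rangle\,dt=i\int_0^\infty\bar z\,q_T\,d\tau+O(T^{1/2-n/4}).$$
Here we replaced $e^{-itH_0}F_T$ by its value at $x=0$, using $\|\nabla e^{-i\tau H_0}F\|_\infty\lesssim\langle\tau\rangle^{-n/2}$ and $\|xV\psi\|_{L^1}\lesssim1$.

Integrating by parts and passing to the limit gives $\int_0^\infty\bar z'Q=0$. So the Fourier transform of $1_{\tau>0}Q$ vanishes on an open half-line. It is the distributional boundary value of a function holomorphic in a half-plane, so it vanishes identically.

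**Step 3: $I_T\to0$.** If $n=4$, then $K$ is integrable, and $q_T$ is bounded and tends to $0$ weak-$*$. Hence $I_T\to0$.

If $n=3$, write $I_T=\int_0^2p_T\,d\overline{Q_T}$, where
$$p_T(\tau)=-\int_0^\infty\partial_yK(\tau,y)\,Q_T(\tau+y)\,dy .$$
We have $|\partial_yK|+|\partial_\tau\partial_yK|\lesssim y^{-1/2}\langle y\rangle^{-2}$. By Step 2, $p_T$ is bounded in $C^{3/4}[0,2]$ and tends to $0$ uniformly. It therefore tends to $0$ in $C^{1/2}$. Since $\frac12+\frac34>1$, Young's inequality for Stieltjes integrals [Yo] gives $|I_T|\lesssim\|p_T\|_{C^{1/2}}\|Q_T\|_{C^{3/4}}\to0$.

**Step 4: $j=1$.** For a unit vector $\xi$ put $\xi(t)=e^{itH_0}e^{-itH_1}\xi$, so that $\langle\xi,e^{itH_1}\psi(t)\rangle=\langle\xi(t),\phi(t)\rangle$. Duhamel's formula and the dual of (3.1) give
$$\|\xi(t')-\xi(t)\|^2\lesssim\int_t^{t'}\|we^{-iuH_1}\xi\|^2du .$$
Split $[1,2]$ into $J$ equal intervals $I_l$, and freeze $\xi(T\tau)$ on each. By Cauchy–Schwarz and (3.1), the total error is $O(J^{-1/2})$, uniformly in $\xi$ and $T$. The norm in the lemma is therefore at most
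$$\sum_l\Big\|\int_{I_l}h(\tau)\phi(T\tau)\,d\tau\Big\|+CJ^{-1/2}.$$
Let $T\to\infty$ and then $J\to\infty$. ∎

## 5. Proof of Theorem 1

Let $I$ be a bounded interval, and let $\mathfrak H=L^2(I;\mathcal H)\subset L^2(\mathbb R;\mathcal H)$. For an operator-valued function $S(E)$, the bold letter $\mathbf S$ denotes the compression of the Fourier multiplier $S(i\partial_t)$ to $\mathfrak H$. Inequalities between symbols pass to these operators. The operator $e^{ist}\mathbf Se^{-ist}$ has symbol $S(E+s)$.

**Proposition 5.1.** *There are $\delta,s_0,C_1>0$, depending only on $n,\sigma,A$, with the following property. Let $0<s\le s_0$, and let $\mathcal F\subset\mathfrak H$ be a finite-dimensional subspace such that*
$$|\langle F',(b^{-1}-\mathbf G)F\rangle|\le\delta\,(\mathbf W+\mathbf Y)[F']^{1/2}\,\mathbf W[F]^{1/2}\qquad(F\in\mathcal F,\ F'\in\mathfrak H).\tag{5.1}$$
*Then $\dim\mathcal F\le C_1s|I|$.*

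*Proof.* Let $L_\lambda=b^{-1}-\operatorname{Re}\mathbf G-\lambda\mathbf Y$, so that $L_i=b^{-1}-\mathbf G$. Write $n_-$ for the dimension of the negative spectral subspace. For real $\lambda$ put $\nu(\lambda)=n_-(L_\lambda)$. This is nondecreasing in $\lambda$.

**Step 1: $\nu(3)\le C_0|I|$.** By Lemma 3.1 there is a continuous, compactly supported symbol $X^0$, acting in a fixed finite-dimensional subspace, with $\|X_3-X^0\|\le\frac16$. We may take it self-adjoint. Since $b^{-1}\ge\frac13$, we have $\mathbf X^0>\frac16$ on any subspace where $L_3<0$. Hence
$$\nu(3)\le36\|\mathbf X^0\|_{\rm HS}^2\le\frac{36|I|}{2\pi}\int\|X^0(E)\|_{\rm HS}^2\,dE=:C_0|I| .$$

**Step 2: few eigenvalues near zero, on average over $\lambda$.** Let $s_0=\min(1/\alpha,1/(2M))$ and $\lambda\in[1,2]$. For fixed $E$, consider the continuous function
$$y\mapsto e^{-\alpha y}\big(X_{\lambda+My}(E+y)-\tfrac14\big),\qquad|y|\le s .$$
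By Lemma 3.2, its derivative is at least $\frac c3\mu(|E|+s)\Pi$, except at $y=-E$. The derivative of $e^{-\alpha y}(b^{-1}-\frac14)$ is at most $-\alpha/36$.

Integrate both in $y$, subtract, and use that $b$ commutes with $e^{ist}$. With $c_1=\min(c/3,\alpha/36,1)$ we obtain
$$e^{-\alpha s}\,e^{ist}L_{\lambda+Ms}e^{-ist}\le L_\lambda-c_1\mathbf W,\qquad e^{\alpha s}\,e^{-ist}L_{\lambda-Ms}e^{ist}\ge L_\lambda+c_1\mathbf W .$$

Put $S_\lambda=c_1^{-1}\mathbf W^{-1/2}L_\lambda\mathbf W^{-1/2}$, and let $d(\lambda)$ be the rank of its spectral projection on $[-1,1)$. Then
$$d(\lambda)=n_-(L_\lambda-c_1\mathbf W)-n_-(L_\lambda+c_1\mathbf W)\le\nu(\lambda+Ms)-\nu(\lambda-Ms).$$
By Step 1,
$$\int_1^2d(\lambda)\,d\lambda\le\int_{2-Ms}^{2+Ms}\nu(\lambda)\,d\lambda\le2MC_0s|I| .\tag{5.2}$$

**Step 3: passage to $\lambda=i$.** For $\operatorname{Im}\lambda\ge0$ we have $\operatorname{Re}(iS_\lambda)\ge0$. So $Z_\lambda=(1+iS_\lambda)^{-1}$ is a contraction, holomorphic in $\lambda$ and continuous up to the real axis.

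Let $\xi_1,\dots,\xi_D$ be an orthonormal basis of $\mathbf W^{1/2}\mathcal F$, where $D=\dim\mathcal F$. The function
$$u(\lambda)=\sum_j\operatorname{Re}\,(1-Z_\lambda)[\xi_j]$$
is bounded, nonnegative and harmonic. For real $\lambda$ we have $\operatorname{Re}Z_\lambda=(1+S_\lambda^2)^{-1}$, so $u(\lambda)\ge\frac12(D-d(\lambda))$. The Poisson formula and (5.2) give
$$u(i)\ge\frac1{5\pi}\int_1^2u\ge\frac{D-2MC_0s|I|}{10\pi}.\tag{5.3}$$

For $F\in\mathcal F$, define $F'$ by $\mathbf W^{1/2}F'=(1-Z_i)\mathbf W^{1/2}F$. Then $(c_1\mathbf W+iL_i)F'=iL_iF$. Pairing with $F'$ and taking real parts gives
$$c_1\mathbf W[F']+\mathbf Y[F']\le|\langle F',L_iF\rangle| .$$
By (5.1), $\mathbf W[F']^{1/2}\le(\delta/c_1)\mathbf W[F]^{1/2}$. With $\delta=c_1/(20\pi)$ this gives $u(i)\le D/(20\pi)$. Comparing with (5.3), we get $D\le4MC_0s|I|$. ∎

**Proof of Theorem 1.** Let $\mathcal E\subset\mathcal B_+$ be finite-dimensional. Fix a real $g\in C_c^\infty(1,2)$ with $\|g\|_2=1$. Take $I=[T,2T]$ and $s=\Lambda/T$, where $\Lambda\ge2$ will be chosen below. For $f\in\mathcal E$ put
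$$\Psi(t)=T^{-1/2}g(t/T)\psi(t),\qquad F=bw\Psi .$$
Then $\|\Psi\|=\|f\|$.

For $y>0$ let $R_y=(H_1-i\partial_t-iy)^{-1}$ on $L^2(\mathbb R;\mathcal H)$. Explicitly,
$$R_y\Phi(t)=i\int_{-\infty}^te^{-y(t-t')}e^{-i(t-t')H_1}\Phi(t')\,dt'.$$
Let $\mathbf G_y$ be the compression of $wR_yw$. Its symbol is $G(E+iy)$, and
$$\operatorname{Im}\mathbf G_y[F]=y\|R_ywF\|^2=y\|R_y^*wF\|^2.\tag{5.4}$$
For $j=1,2$, the equation $i\partial_t\psi=(H_1-wbw)\psi$ gives
$$\Psi=R_{j/T}\,wF+T^{-1}R_{j/T}\Psi_j,\qquad\Psi_j=-iT^{-1/2}(g'+jg)(t/T)\,\psi .\tag{5.5}$$
After rescaling,
$$\|T^{-1}R_{j/T}\Psi_j\|^2=\int_1^\infty\Big\|\int_1^\tau e^{-j(\tau-\tau')}(g'+jg)(\tau')\,e^{iT\tau'H_1}\psi(T\tau')\,d\tau'\Big\|^2d\tau .$$
This tends to $0$ by Lemma 4.1 and dominated convergence. The convergence is uniform on the unit sphere of $\mathcal E$, because $\dim\mathcal E<\infty$. Hence
$$\operatorname{Im}\mathbf G_{j/T}[F]=(j+o(1))\,T^{-1}\|f\|^2 .$$
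Subtract the case $j=1$ from the case $j=2$ and use (3.2). For large $T$ this gives
$$T^{-1}\|f\|^2\le C\Lambda^{-1/2}\,\mathbf W[F].\tag{5.6}$$
In particular $f\mapsto F$ is injective.

Multiplying (5.5) by $w$ gives $(b^{-1}-\mathbf G_{1/T})F=T^{-1}wR_{1/T}\Psi_1$ on $I$. By (5.4), (3.2) and (5.6), for every $F'\in\mathfrak H$,
$$|\langle F',(b^{-1}-\mathbf G_{1/T})F\rangle|\le C\big(\operatorname{Im}\mathbf G_{1/T}[F']\big)^{1/2}\,T^{-1/2}\|f\|\le C\Lambda^{-1/4}(\mathbf W+\mathbf Y)[F']^{1/2}\,\mathbf W[F]^{1/2}.$$
By (3.2), replacing $\mathbf G_{1/T}$ by $\mathbf G$ costs at most $C\Lambda^{-1/2}\mathbf W[F']^{1/2}\mathbf W[F]^{1/2}$.

These constants $C$ depend only on $n,\sigma,A$. So we can fix $\Lambda=\Lambda(n,\sigma,A)$ such that (5.1) holds for all large $T$. Taking $T$ so large that also $s\le s_0$, Proposition 5.1 gives $\dim\mathcal E\le C_1\Lambda$. ∎

## 6. Proof of Theorem 2

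Let $P_\pm(\theta)=1-\Omega_\pm(\theta)\Omega_\pm(\theta)^*$ be the projection onto $\mathcal B_\pm(\theta)$. It is measurable in $\theta$. Time translation gives
$$\Omega_\pm(\theta_t)=U_\theta(t,0)\Omega_\pm(\theta)e^{itH_0},\qquad\text{so}\qquad U_\theta(t,0)\mathcal B_\pm(\theta)=\mathcal B_\pm(\theta_t).\tag{6.1}$$

By Theorem 1, $P_+(\theta)$ has finite rank. Hence the bounded functions
$$\rho_R(\theta)=\|1_{|x|>R}P_+(\theta)\|^2+\|1_{H_0>R}P_+(\theta)\|^2,\qquad R\in\mathbb N,$$
decrease pointwise to $0$. By Birkhoff's theorem, the limits $\bar\rho_R(\theta)=\lim_T\frac1{2T}\int_{-T}^T\rho_R(\theta_t)\,dt$ exist almost everywhere, and $\int\bar\rho_R=\int\rho_R\to0$. Since $\bar\rho_R$ decreases in $R$, it tends to $0$ almost everywhere.

For such $\theta$, (6.1) shows that $\mathcal B_+(\theta)\subset\mathcal H_{\rm b}(\theta)$. The same argument applies to $\mathcal B_-$. The reverse inclusions always hold, so (AC) follows. ∎

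## 7. Proof of Theorem 3

The construction is by successive approximation, in the style of Anosov–Katok [AK]. At each step, a small slow modulation makes a bound state lend part of its mass periodically to a very wide cloud. The notation of this section is independent of Sections 3–5.

Let $r=|x|$ and $B=\{r\le2\}$. For $\mu>0$ define the unit vector
$$e_\mu(x)=(2\pi)^{-1/2}\mu^{1/4}e^{-\sqrt\mu\,r}/r .$$
Then $e^{i\mu t}e_\mu$ solves the free equation for $x\neq0$. The inner product
$$\gamma_m=\langle e_{m\mu},e_{(m+1)\mu}\rangle=\frac{2(m(m+1))^{1/4}}{\sqrt m+\sqrt{m+1}}=1-O(m^{-2})$$
does not depend on $\mu$.

Given $\Lambda\in(0,\infty)^d$, call a pair $(v,\Psi)$ of smooth functions on $\mathbb T^d\times\mathbb R^3$, radial in $x$, *admissible* if:

- $v$ is real and vanishes for $r\ge2$;
- $i\Lambda\cdot\partial_\vartheta\Psi=(H_0+v)\Psi$, $\|\Psi(\vartheta)\|=1$, and $\Psi\ne0$ on $\mathbb T^d\times B$;
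- for $r\ge2$, $\Psi$ is a finite sum $\sum_lc_le^{il\cdot\vartheta}e_{l\cdot\Lambda}$, with all $l\cdot\Lambda>0$.

For an example with $d=1$ and $\Lambda=\lambda_0$, take a smooth positive radial unit vector $\varphi$ proportional to $e_{\lambda_0}$ for $r\ge1$. Put $\Psi=e^{i\vartheta}\varphi$ and $v=\Delta\varphi/\varphi-\lambda_0$.

For $m\ge1$, $\lambda>0$ and $\tau\in\mathbb T$ define
$$\Gamma(\tau)=\tfrac14\big(e^{im\tau}e_{m\lambda}-e^{i(m+1)\tau}e_{(m+1)\lambda}\big),\qquad p(\tau)=\alpha+\beta e^{i\tau},\qquad\alpha\pm\beta=\sqrt{(7\pm\gamma_m)/8}.$$
Then
$$\|\Gamma(\tau)\|^2=\tfrac18(1-\gamma_m\cos\tau),\qquad|p(\tau)|^2=\tfrac78+\tfrac18\gamma_m\cos\tau=1-\|\Gamma(\tau)\|^2.\tag{7.1}$$
Call a function of $(\vartheta,\tau,x)$ *small* if it and each of its derivatives are $O(\lambda^{1/4})$ on $\mathbb T^{d+1}\times B$ as $\lambda\to0$.

**Lemma 7.1.** *Fix an admissible pair $(v,\Psi)$ and $m\ge1$. For all sufficiently small $\lambda$ there is a pair $(v^+,\Psi^+)$, admissible for $(\Lambda,\lambda)$, such that $v^+-v$ is small and*
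$$\sup_{\vartheta,\tau}\|\Psi^+-p\Psi-\Gamma\|=O(\lambda^{1/4}).$$

*Proof.* Let $D=\Lambda\cdot\partial_\vartheta+\lambda\partial_\tau$. Let $0\le\chi\le1$ be smooth and radial, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Put
$$\Phi_0=p\Psi+\chi\Gamma+\beta e^{i\tau}\chi\sum_lc_le^{il\cdot\vartheta}(e_{l\cdot\Lambda+\lambda}-e_{l\cdot\Lambda}).$$
This has the required form for $r\ge2$, and $\Phi_0-p\Psi$ is small. The last term is $O(\lambda)$ in $L^2$.

*Correcting the mass.* Both $\|(1-\chi)\Gamma\|$ and $\|\chi\Gamma\|_{L^\infty}$ are $O(\lambda^{1/4})$, and $\Psi$ decays exponentially. All these bounds persist under differentiation in $(\vartheta,\tau)$. So, by (7.1), $\|\Phi_0\|^2-1$ is small. Set
$$\Phi=(1+\epsilon(1-\chi))^{1/2}\Phi_0,\qquad\epsilon=\frac{1-\|\Phi_0\|^2}{\int(1-\chi)|\Phi_0|^2dx}.$$
Then $\|\Phi\|=1$, and $\Phi-p\Psi$ is small. In particular $\Phi\ne0$ on $B$.

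Define $v_1=(iD+\Delta)\Phi/\Phi$ on $B$, and $v_1=0$ outside. It is smooth, because the numerator vanishes for $r\ge2$. Also $v_1-v$ is small.

*Making the potential real.* Let $\rho=|\Phi|^2$. For real $S$, the potential corresponding to $e^{iS}\Phi$ is
$$v^+=v_1-DS-|\nabla S|^2+i\Delta S+2i\nabla S\cdot\nabla\Phi/\Phi .$$
Its imaginary part is $\operatorname{Im}v_1+\rho^{-1}\operatorname{div}(\rho\nabla S)$. This vanishes if
$$\rho\nabla S=-x\int_0^1(\rho\operatorname{Im}v_1)(yx)\,y^2dy .$$
The right side is a smooth radial field. It vanishes for $r\ge2$, because $\int\rho\operatorname{Im}v_1\,dx=\frac12D\|\Phi\|^2=0$. So there is a small smooth radial solution $S$ that vanishes for $r\ge2$. Take $\Psi^+=e^{iS}\Phi$. ∎

**Iteration.** The set $\mathbb Z^2\cdot\omega$ is dense in $\mathbb R$. Start from the example above with $\lambda_0=k_0\cdot\omega>0$. At step $j\ge1$, apply the lemma with $m=2^j$ and a small $\lambda_j=k_j\cdot\omega>0$.

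Substitute $k_i\cdot\theta$ for the $i$-th angle. This gives potentials $v_j$ on $\mathbb T^2\times\mathbb R^3$, and normalized quasi-periodic solutions $\psi_j(t)$ for $v_j(\omega t,x)$. Put $t_0=1$. After step $j$, choose $t_j>t_{j-1}+1$ with $\|\psi_j(\pm t_j)-\psi_j(0)\|<1/j$.

We take $\lambda_j<\lambda_{j-1}/3$ so small that:

1. $v_j-v_{j-1}$, and its derivatives of order at most $j$ in $\omega\cdot\partial_\theta$ and $\partial_x$, are bounded by $2^{-j}/t_{j-1}$;
2. $\|\psi_j(t)-p_j(\lambda_jt)\psi_{j-1}(t)-\Gamma_j(\lambda_jt)\|\le2^{-j}$ for all $t$;
3. $\|1_{r\le j}\Gamma_j(\tau)\|\le2^{-j}$ for all $\tau$.

By condition 1, $v_j$ converges to a function $v$ with the stated regularity. Moreover $\|v_j-v_{j-1}\|_{C^j}\le C_j|k_j|^j\lambda_j^{1/4}$, with $C_j$ independent of $k_j$. If $\omega$ is Liouville, meaning $\inf_{k\ne0}|k|^a|k\cdot\omega|=0$ for every $a$, this can be made at most $2^{-j}$. Then $v\in C^\infty$.

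**The limit state does not scatter.** By (7.1) and condition 2, $\|\psi_j(0)-\psi_{j-1}(0)\|\lesssim2^{-j}$. So $\psi_j(0)$ converges to a unit vector $f$. Duhamel's formula gives
$$\|\psi(t)-\psi_j(t)\|\le\|f-\psi_j(0)\|+2^{-j}|t|/t_j .$$
Hence $\psi(\pm t_j)\to f$. Scattering solutions tend weakly to $0$ and inner products are conserved. Therefore $f\in\mathcal B_+\cap\mathcal B_-$.

**It is not bound.** For an integer $J\ge R$, conditions 2 and 3 and the bound $|p_j|\le1$ give
$$\|1_{r\le R}\psi(t)\|\le\prod_{J<j\le2J}|p_j(\lambda_jt)|+2^{1-J}.$$
By (7.1) and $\lambda_j<\lambda_{j-1}/3$, the square of this product has time mean $(7/8)^J$. Letting $J\to\infty$ proves (1.2). Thus $f\notin\mathcal H_{\rm b}$, and (AC) fails. ∎

## 8. Proof of Theorem 4

If $\theta^j\to\theta$, the propagators converge in norm, locally uniformly in time, and $a_{\theta^j}(t)\to a_\theta(t)$ strongly. Cook's integral converges uniformly in $\theta$ on Schwartz functions, so $\Omega_\pm(\theta)$ is strongly continuous.

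### 8.1. Part (a)

Let $n\ge5$, and let $P(\theta)$ be the projection onto $\mathcal B(\theta)=\mathcal B_+(\theta)\cap\mathcal B_-(\theta)$. We use the double Duhamel argument, as in [T]. For $f\in\mathcal B_-$ we have, weakly, $f=\int_{-\infty}^0\phi'$ and $\Omega_+^*f-f=\int_0^\infty\phi'$. Hence
$$\|f\|^2=\langle f,\Omega_+^*f\rangle-\int_{-\infty}^0\int_0^\infty\langle aw\psi(t),k(t-t')\,aw\psi(t')\rangle\,dt'dt .\tag{8.1}$$

**Claim.** Suppose that $\theta^j\to\theta$, $f_j\in\mathcal B_-(\theta^j)$ and $f_j\rightharpoonup f$. Suppose also that $\Omega_+^*(\theta^j)f_j\rightharpoonup0$ and $\langle f_j,\Omega_+^*(\theta^j)f_j\rangle\to0$. Then $f\in\mathcal B(\theta)$ and $f_j\to f$ in norm.

Indeed, strong continuity of $\Omega_\pm$ gives $\Omega_\pm^*(\theta)f=0$. The double integrals in (8.1) converge as $j\to\infty$, since $k(t)$ is compact and $O(\langle t\rangle^{-5/2})$. So $\|f_j\|\to\|f\|$, which proves the Claim.

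By the Claim, the set $\{(\theta,f):f\in\mathcal B(\theta),\ \|f\|=1\}$ is compact. Thus orbits in $\mathcal B$ are precompact, and $\mathcal B=\mathcal H_{\rm b}$. The sets $\{\theta:\dim\mathcal B(\theta)\ge d\}$ are closed and invariant, so the dimension is constant by minimality. Orthonormal bases therefore subconverge to orthonormal bases, and $P(\theta)$ is norm continuous.

Now let $f\in\mathcal B_-(\theta)$ be orthogonal to $\mathcal B(\theta)$. Choose $t_j\to-\infty$ such that $\theta^j=\theta_{t_j}$ converges and $f_j=\psi(t_j)$ converges weakly. By (6.1),
$$\Omega_+^*(\theta^j)f_j=e^{-it_jH_0}\Omega_+^*(\theta)f\rightharpoonup0,\qquad\langle f_j,\Omega_+^*(\theta^j)f_j\rangle=\langle\phi(t_j),\Omega_+^*(\theta)f\rangle\to0 .$$
By the Claim, $f_j$ converges in norm to a bound state. Since $P(\theta^j)f_j=0$ and $P$ is continuous, the limit is $0$. So $f=0$. Thus $\mathcal B_-=\mathcal B$, and likewise $\mathcal B_+=\mathcal B$. ∎

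### 8.2. An a priori estimate

For bounded $u:\mathbb R\to\mathcal H$ define
$$\mathcal Ku(t)=i\int_{-\infty}^tk(t-t')\,au(t')\,dt',\qquad\mathcal Ju(t)=i\int_{-\infty}^tP(\theta_t)e^{-i(t-t')H_0}w\,au(t')\,dt',$$
$$e_u(t)=\|u(t)+\mathcal Ku(t)\|+\|\mathcal Ju(t)\| .$$
In the setting of (d), put $P=0$.

A bound solution satisfies $\psi(t)=i\int_t^\infty e^{i(t'-t)H_0}V\psi(t')\,dt'$ weakly. Hence $\|we^{iyH_0}P\|\lesssim\int_y^\infty\|k\|\lesssim\langle y\rangle^{-3/2}$ for $y\ge0$ and $n\ge5$. So the kernels of $\mathcal K$ and $\mathcal J$ are compact-valued and $O(\langle t-t'\rangle^{-3/2})$.

**Lemma 8.1.** *Assume $n\ge5$ and minimality, or the hypothesis of (d). For $2\le p<\infty$, uniformly in $\theta$ and in bounded $u$,*
$$\|u\|_{L^p(\mathbb R;\mathcal H)}^p\lesssim\sum_{j\in\mathbb Z}\ \sup_{[j,j+1]}e_u^p .$$

*Proof.* **Step 1: $e_u=0$ implies $u=0$.** In case (d) this is the hypothesis. Otherwise, for $t\ge-R$ put
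$$\psi_R(t)=-i\int_{-R}^te^{-i(t-t')H_0}wau\,dt' .$$
Then $\|w\psi_R(t)-u(t)\|\lesssim\langle t+R\rangle^{-3/2}$. Since $a$ is real,
$$\frac d{dt}\|\psi_R\|^2=2\operatorname{Im}\langle w\psi_R-u,au\rangle .$$
So $\psi_R$ is bounded in $\mathcal H$, uniformly in $R$. It converges weakly to a solution $\psi$ with $w\psi=u$.

Testing against Schwartz functions shows that $e^{itH_0}\psi(t)\rightharpoonup0$ as $t\to-\infty$. By (a), $\psi$ is bound. Therefore $\psi(t)=P(\theta_t)\psi(t)=-\mathcal Ju(t)=0$.

**Step 2: $\sup\|u\|\le C\sup e_u$.** This is a limit operator argument (see [RRS]). If the bound fails, then after translating we find $\theta^j\to\theta$ and $u_j$ with
$$\|u_j(0)\|=1,\qquad\sup\|u_j\|\le2,\qquad\sup e_{u_j}\to0 .$$
We may assume $u_j\to u$ weak-$*$. The kernels are compact-valued and integrable, and $P$ is continuous. So $\mathcal K_{\theta^j}u_j(t)\to\mathcal K_\theta u(t)$ and $\mathcal J_{\theta^j}u_j(t)\to\mathcal J_\theta u(t)$ in norm, for every $t$.

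Thus $e_u=0$ almost everywhere, and $u=0$ by Step 1. But then $u_j(0)\to-\mathcal Ku(0)=0$, a contradiction.

**Step 3: localization.** Let $\chi$ be a Lipschitz function equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Put
$$U_j=\sup_{[jR,(j+1)R]}\|u\|,\qquad E_j=\sup_{[(j-1)R,(j+2)R]}e_u .$$
Apply Step 2 to $\chi_ju$, where $\chi_j(t)=\chi(t/R-j)$. The commutators of $\chi_j$ with $\mathcal K$ and $\mathcal J$ have kernels $O(|\chi_j(t)-\chi_j(t')|\langle t-t'\rangle^{-3/2})$. Hence
$$U_j\le CE_j+CR^{-1/2}\sum_l\langle j-l\rangle^{-3/2}U_l .$$
Fix $R$ so large that the last convolution kernel has $\ell^1$ norm at most $\frac12$. Since $(U_j)$ is bounded, iteration gives $\|U\|_{\ell^p}\le2C\|E\|_{\ell^p}$. ∎

### 8.3. Parts (b), (c) and (d)

Let $P(\theta)f=0$ and $u=1_{t\ge0}\,w\psi$. Then $e_u=0$ for $t<0$. For $t\ge0$, Duhamel's formula gives
$$u+\mathcal Ku=we^{-itH_0}f,\qquad\mathcal Ju=P(\theta_t)e^{-itH_0}f .\tag{8.2}$$
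For any choice of $t_j\in[j,j+1]$, the $TT^*$ argument and Schur's test give $\sum_j\|we^{-it_jH_0}f\|^2\lesssim\|f\|^2$. This controls the first expression in (8.2), which is all that is needed for (d).

For the second expression, expand $P(\theta_t)$ in an orthonormal basis of bound solutions. It suffices to estimate $h(t)=\langle\phi(t),f\rangle$, where $\phi$, $\kappa$ and $q$ now belong to a normalized bound solution.

**The case $n=5$.** Let $t_0\to-\infty$ in (2.5) and use (2.3). This gives $|\langle\phi(t),\phi(t')\rangle|\lesssim\langle t-t'\rangle^{-1/2}$. Convolution with $\langle j\rangle^{-1/2}$ maps $\ell^{4/3}$ to $\ell^4$, so $\sum_j|h(t_j)|^4\lesssim\|f\|^4$ by $TT^*$. Lemma 8.1 with $p=4$ gives the estimate in (c).

**The case $n\ge6$.** We have $|h'(t)|\lesssim\|we^{-itH_0}f\|$, and
$$\sum_j\sup_{[j,j+1]}|h|^2\lesssim\|h\|_2^2+\|h'\|_2^2 .$$
By (3.1), it suffices to show $\|h\|_2\lesssim\|f\|$. By duality and (2.6) with $t_0\to-\infty$, this follows from
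$$\Big|\iint_{\mathbb R^2}(g(t)-g(t'))^2\kappa(t,t')\,dt\,dt'\Big|\lesssim\|g'\|_2^2\qquad(g\text{ real},\ g'\in C_c^\infty).\tag{8.3}$$
Since $\int(g(t+y)-g(t))^2dt\le y^2\|g'\|_2^2$, any part of $\kappa$ that is $O(\langle t-t'\rangle^{-7/2})$ satisfies (8.3). By (2.3), this settles $n\ge7$.

For $n=6$, take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. By (2.4), it remains to bound
$$\iint\frac{(g(t)-g(t'))^2}{(t-t')^3}\,(1-\chi(t-t'))\,\overline{q(t)}q(t')\,dt\,dt' .\tag{8.4}$$
We use the Calderón–Coifman–Meyer estimate for the second commutator, in the form [M, Theorem 1.1]:
$$\Big\|\,\mathrm{p.v.}\!\int\frac{(g(t)-g(t'))^2}{(t-t')^3}\,q(t')\,dt'\Big\|_{L^1_t}\lesssim\|g'\|_2^2\,\|q\|_\infty\qquad(q\in C_c^\infty).$$
The function $1-\chi$ is the Fourier transform of a finite measure, and modulating $q$ does not change $\|q\|_\infty$. So (8.4) is $O(\|g'\|_2^2\|q\|_\infty^2)$ for $q\in C_c^\infty$. The kernel in (8.4) is integrable on $\mathbb R^2$, so this bound extends to all bounded $q$. This proves (8.3).

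**Strichartz estimates.** In cases (b) and (d), Lemma 8.1 and time reversal now give $\|w\psi\|_{L^2L^2}\lesssim\|f\|$. Hence
$$\|V\psi\|_{L^2L^{2n/(n+2)}}\le\|w\|_{L^n}\|w\psi\|_{L^2L^2}\lesssim\|f\| .$$
The free Strichartz estimates of Keel–Tao [KT] give the bound on $\|\psi\|_{L^pL^r}$. The endpoint $p=2$ and Hölder's inequality give the weighted bound for every $\eta>1$.

**Failure of (1.3) for $n=5$.** The mechanism is the known slow decay caused by a zero eigenvalue [J]. Here is a direct proof. Let $\varphi>0$ be smooth and radial, with $\varphi=|x|^{-3}$ for $|x|\ge1$. Put $V=\Delta\varphi/\varphi\in C_c^\infty$. Then $\varphi$ is a stationary bound state, and $\hat\varphi(\xi)\sim c|\xi|^{-2}$ as $\xi\to0$, with $c\ne0$.

If (1.3) held, then (8.2) and the $L^2$ boundedness of $\mathcal J$ would give
$$\|\langle\varphi,e^{-itH_0}f\rangle\|_{L^2(\mathbb R)}\lesssim\|f\|\qquad\text{for all }f\perp\mathcal H_{\rm b}.$$
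For radial $f$, Plancherel's theorem shows that the square of the left side is a positive constant times $\int|\xi|^3|\hat\varphi|^2|\hat f|^2d\xi$. If $\hat f$ is supported in $|\xi|\le\epsilon$, this is $\gtrsim\epsilon^{-1}\|f\|^2$. Since $\mathcal H_{\rm b}$ is finite-dimensional, there is a nonzero such $f\perp\mathcal H_{\rm b}$ for every $\epsilon$. This is a contradiction. ∎
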